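\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Sphere}[1]{{\bf S}^{#1}}
\newcommand{\g}{{\bf g}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Smooth conjugacy and real-analytic integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct real-analytic riemannian metrics on $\Sphere{2}$, arbitrarily
close to the round one, for which: (1) the geodesic flow is $C^\infty$
conjugate to that of an ellipsoid; (2) every real-analytic first integral on
the unit sphere bundle is constant; and (3) there is a quasi-analytic
Morse--Bott first integral. The ellipsoid may be replaced by any positively
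curved real-analytic surface with a non-degenerate real-analytic integral,
provided its flow is not periodic, and this proviso is necessary. The examples
answer a question of Butler. They show that the smooth dynamics of a geodesic
flow does not determine whether it is real-analytically integrable.
\end{abstract}

\maketitle

\section{Introduction}

Kozlov~\cite{Koz} and Ta\u{\i}manov~\cite{Tai} found topological obstructions
to the integrability of a real-analytic geodesic flow by real-analytic first
integrals. The $3$-manifolds of Butler~\cite{But00} and of Bolsinov and
Ta\u{\i}manov~\cite{BT} show that Ta\u{\i}manov's obstructions do not apply to
smooth integrals. In~\cite{But06}, Butler gives a real-analytic metric on
${\bf T}^2\times\Sphere{2}$ that is smoothly but not real-analytically
integrable, although the manifold itself presents no obstruction. All these
examples depend on an infinite fundamental group, and Butler asks whether there
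are simply-connected ones. We show that there are, already in dimension two.

From now on, analytic means real-analytic. For a closed, connected riemannian
surface $(\Sigma,\g)$, let $S_\g\Sigma$ be the bundle of unit covectors and
$\alpha_\g$ its Liouville form. The geodesic flow is the Reeb flow of
$\alpha_\g$. It is {\em periodic} if its time-$T$ map is the identity for some
$T>0$. A first integral on $S_\g\Sigma$ is {\em non-degenerate} if its critical
set consists of finitely many circles, along each of which the transverse
hessian is non-degenerate.

\begin{thm}\label{thm:a}
Let $(\Sigma,\g_0)$ be a closed analytic surface of positive curvature. Assume
that its geodesic flow has a non-degenerate analytic first integral $F_0$ and
is not periodic. Then there are analytic metrics $\g=e^{2f}\g_0$, with $f$
arbitrarily small on a fixed complex neighbourhood of $\Sigma$, such that
\begin{enumerate}
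\item there is a $C^\infty$ diffeomorphism
$\Psi:S_{\g_0}\Sigma\to S_\g\Sigma$ with $\Psi^*\alpha_\g=\alpha_{\g_0}$;
hence the geodesic flows are conjugate, and that of $\g$ is completely
integrable with the non-degenerate smooth integral $F_0\circ\Psi^{-1}$;
\item every analytic first integral on $S_\g\Sigma$ is constant; and
\item the geodesic flow of $\g$ has zero topological entropy.
\end{enumerate}
\end{thm}

Periodic flows must be excluded. A flow conjugate to a periodic one is
periodic, and if it is analytic, then averaging over the period produces
non-constant analytic integrals. The theorem applies to every non-round
ellipsoid: the integrals of Clairaut and Jacobi are non-degenerate~\cite{BF},
and the flow is not periodic because the principal ellipses do not all have the
same length~\cite{GG}. It also applies to the antipodal quotients of these
ellipsoids. So there are examples arbitrarily close to the round metrics on
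$\Sphere{2}$ and $\R\PP^2$.

In view of part 1, no smooth invariant of the flow can account for part 2. The
obstruction lies in the complex domain. Near an elliptic closed geodesic, the
flow of $\g_0$ has resonant complex tori on which the transverse action is
negative. They contain no real points, and we break infinitely many of them
without changing the real flow. This can be done so gently that the
conjugacy misses analyticity by as little as one likes.

\begin{thm}\label{thm:b}
Let $\Lambda_m\geq1$ be any sequence that tends to infinity. In
Theorem~\ref{thm:a}, one can arrange that $\Psi$ is analytic away from the two
orbits of a single closed geodesic, and that
\[
\|u\circ\Psi^{\pm1}\|_{C^m}\leq C_u^{\,m+1}\,\Lambda_m^m\,m!\qquad(m\geq0)
\]
for every analytic function $u$ on the target of $\Psi^{\pm1}$. In particular,
the integral $F_0\circ\Psi^{-1}$ satisfies these bounds.
\end{thm}

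The norms are taken in a fixed finite analytic atlas. For a bounded sequence
the estimate would imply analyticity. For $\Lambda_m=\log(m+3)$ the integral
lies in a quasi-analytic Denjoy--Carleman class, and in every Gevrey class of
index greater than $1$.

\begin{thm}\label{thm:c}
Let $\g$ be as in Theorem~\ref{thm:a}, and let $(N,{\bf k})$ be a closed
analytic riemannian manifold with completely integrable geodesic flow. The
geodesic flow of $\g\times{\bf k}$ is completely integrable with smooth
integrals. It is not integrable, commutatively or non-commutatively, with
analytic integrals. In particular, there are simply-connected examples on
$\Sphere{2}\times\Sphere{n-2}$ for every $n\geq4$, arbitrarily close to the
product of round metrics.
\end{thm}

\noindent{\em Remarks.} (1) Abbondandolo and Mazzucchelli~\cite{AM} prove that
positively curved analytic spheres of revolution with the same marked length
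spectrum have analytically conjugate geodesic flows. By Theorem~\ref{thm:a},
if only one of the two metrics is symmetric, then even a smooth conjugacy does
not yield an analytic one. A smoothly but not analytically integrable
hamiltonian on $\R^4$ is given in~\cite{GZ}.

(2) Liu, Liu, Ures and Zhang~\cite{LLUZ}, Clarke~\cite{Cla}, and Chen and
Yang~\cite{CY} use the Nash--Moser theorem to realize perturbations of return
maps by smooth metrics on $\Sphere{2}$. We need analytic metrics, and obtain
them in section 2 by a twistor construction. The surface $Z$ used there is the
transport twistor space of Bohr and Paternain~\cite{BP}, and the recovery of a
metric from holomorphic curves follows an idea of LeBrun and Mason~\cite{LM}.
Lemma~\ref{lem:ext} is an analogue of the extension theorems for pseudoconcave
surfaces in~\cite{Kir,EH}, proved with weights in the manner of~\cite{Cor}.
Berger~\cite{Ber} constructs analytic dynamics by deforming a complex
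structure, and Krikorian~\cite{Kri} works on complex domains with holes around
the resonances. Both ideas are used in section 3. That broken resonances
obstruct integrals goes back to Poincar\'e.

(3) The only dimension $n\geq2$ in which we have no simply-connected example
is $n=3$. {\em Is there an example on $\Sphere{3}$?} We also do not know whether
Theorem~\ref{thm:a} holds for degenerate $F_0$, or has an analogue on
${\bf T}^2$.

\section{The complex geometry of the unit sphere bundle}

In this section we assume only that $\g_0$ is analytic, with curvature $K>0$.

\subsection{The threefold $P$}\label{ssec:P}

Let $M$ be the universal cover of $\Sigma$, regarded as a Riemann sphere. Let
$W$ be a thin neighbourhood of the diagonal in $M\times\overline M$; it is a
complexification of $M$. Take local holomorphic coordinates $(z,w)$ in which
the diagonal is $w=\bar z$ and $\g_0=e^{2\lambda(z,w)}\,dz\,dw$. The complex
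unit covectors are
\begin{equation}\label{eq:alpha}
\alpha=\tfrac12e^{\lambda}(\mu^{-1}dz+\mu\,dw),\qquad\mu\in\C^*.
\end{equation}
Adding the divisors $D_+=\{\mu=0\}$ and $D_-=\{\mu=\infty\}$ gives a
$\PP^1$-bundle $P\to W$, with complex structure $J$. We read
(\ref{eq:alpha}) as a meromorphic contact form on $P$. Its Reeb field is
\begin{equation}\label{eq:X}
X=e^{-\lambda}\bigl(\mu\,\partial_z+\mu^{-1}\partial_w
+(\lambda_w-\mu^2\lambda_z)\,\partial_\mu\bigr).
\end{equation}

Let $G$ be the finite group generated by the conjugation
$\sigma(z,w,\mu)=(\bar w,\bar z,1/\bar\mu)$, the reversal
$\iota(z,w,\mu)=(z,w,-\mu)$ and, if $\Sigma=\R\PP^2$, the holomorphic lift
$\kappa$ of the deck transformation. The fixed set of $\sigma$ is
$S=S_{\g_0}M$, and
\[
\sigma^*\alpha=\bar\alpha,\qquad\iota^*\alpha=-\alpha,\qquad
\kappa^*\alpha=\alpha.
\]

\noindent{\em Terminology}: A complex $1$-form $\beta$ is {\em symmetric} if it
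transforms as $\alpha$ does under those elements of $G$ that preserve its
domain. It is {\em admissible} if also $d\beta\wedge d\beta=0$. It need not be
holomorphic for $J$.
\medskip

Let $\beta$ be admissible and $C^1$-close to $\alpha$. Then $d\beta$ is
decomposable, so $\Theta=\beta\wedge d\beta$ is a closed decomposable $3$-form
with $\Theta\wedge\overline\Theta\neq0$. Its factors are the $(1,0)$-forms of
an almost complex structure $J_\beta$. Since $\Theta$ is closed, the
Newlander--Nirenberg theorem shows that $J_\beta$ is a complex structure. For
this structure $\beta$ has type $(1,0)$ and $d\beta$ has type $(2,0)$, so
$\beta$ is a holomorphic contact form.

\begin{prop}\label{prop:real}
Fix a $G$-invariant neighbourhood $\mathcal N$ of $S$ in
$P\setminus D_\pm$. Let $\beta$ be a smooth admissible form on $\mathcal N$
that is sufficiently $C^\infty$-close to $\alpha$. Then there is an analytic
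metric $\g=e^{2f}\g_0$ on $\Sigma$ and a $G$-equivariant $C^\infty$
diffeomorphism $\Psi$, from a neighbourhood of $S$ onto a complex neighbourhood
of $S_\g M$, which is $J_\beta$-holomorphic and satisfies
$\Psi^*\alpha_\g=\beta$. As $\beta\to\alpha$, $f$ tends uniformly to $0$ on a
fixed complex neighbourhood of $\Sigma$.
\end{prop}

The proof extends $\beta$ to $P$, with simple poles along $D_\pm$, and then
deforms the fibres of $P$. The curvature hypothesis is used in the first step.

\subsection{The surface $Z$}\label{ssec:Z}

Let $Z=\{w=\bar z,\ |\mu|<1\}$, $D=Z\cap D_+$ and $\omega=d\alpha|_Z$. The map
$(z,\mu)\mapsto\mu e^{-\lambda}\partial_z$ identifies $Z$ with the unit disc
bundle of $TM$. On $Z$, therefore, $\mu$ is the tautological section of the
hermitian line bundle $T$ pulled back from $TM$.

By (\ref{eq:X}), the field $\mu X$ is holomorphic near $D_+$ and tangent to
$D_+$, and its complex integral curves are transverse to $Z$. Let $\pi$ be the
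projection along these curves of a tubular neighbourhood of $Z$ onto $Z$. The
function $\pi^*\mu/\mu$ is smooth and nowhere zero. Being a transversal to a
holomorphic foliation, $Z$ is a complex surface. Its $(1,0)$-forms are the
factors of $\mu^2\omega$. From
\[
d\alpha=\tfrac12e^\lambda\bigl((\mu\lambda_z-\mu^{-1}\lambda_w)\,dz\wedge dw
+d\mu\wedge(dw-\mu^{-2}dz)\bigr)
\]
we see that $\mu^2\omega$ and $\mu\,\omega\wedge d\mu$ are smooth on $Z$, and
that $\mu^2\omega=\frac12e^\lambda dz\wedge d\mu$ along $D$. So $D$ is a
rational curve whose normal bundle has degree $\deg TM=2$.

Fix radii $0<r_1<r_2<r_3<r_4<1$ such that $\mathcal N$ contains
$\{w=\bar z,\ r_1\leq|\mu|\leq1/r_1\}$. The {\em shell} is
$Z\cap\{r_1\leq|\mu|\leq r_4\}$. Let $a_1$ be a $C^\infty$-small symmetric
$1$-form on the shell such that $(\omega+da_1)^2=0$. Choose a cut-off function
$\chi(|\mu|)$ that is $0$ near $[0,r_1]$ and $1$ on $[r_2,r_4]$, and put
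\[
\omega_1=\omega+d(\chi a_1),\qquad Y=Z\cap\{|\mu|<r_3\},\qquad
\delta=r_3^2-|\mu|^2.
\]
The form $\omega_1^2$ is small and is supported in $\{r_1\leq|\mu|\leq r_2\}$.

For a section $v$ of $T^{-1}$ and a $T^{-1}$-valued $1$-form $b$, define
\[
Av=\mu\,\omega_1\wedge d(\mu v),\qquad Bb=\mu\,\omega_1\wedge d(\mu b).
\]
These operators have smooth coefficients, also along $D$. The symbol of $A$ at
a real covector $\xi\neq0$ is $\mu^2\omega_1\wedge\xi$, which is non-zero.
Stokes' theorem, applied to the smooth form $\mu^2v\,\omega_1\wedge b$, gives
\begin{equation}\label{eq:transp}
\int_Yv\,Bb=-\int_YAv\wedge b\qquad(v\in C_c^\infty(Y;T^{-1})).
\end{equation}
Fix a riemannian metric on $\overline Y$. The constants below are independent
of $a_1$.

\begin{lem}\label{lem:est}
If $a_1$ is small enough, then
$\int_Y\delta^{40}|v|^2\leq C\int_Y\delta^{40}|Av|^2$ for all
$v\in C_c^\infty(Y;T^{-1})$.
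\end{lem}

\begin{proof}
Writing $\mu=e^{i\vartheta-\tau}$ identifies $Z\setminus D$ with
$S\times(0,\infty)$. On $S$, let $X$ be the geodesic field,
$V=\partial_\vartheta$ and $H=[V,X]$, so that $[H,V]=X$ and $[X,H]=KV$. If
$\alpha,\alpha^\perp,\varpi$ is the coframe dual to $X,H,V$, then
$\alpha|_Z=\cosh\tau\,\alpha+i\sinh\tau\,\alpha^\perp$ and
\[
\omega=(\varpi+i\,d\tau)\wedge(\cosh\tau\,\alpha^\perp-i\sinh\tau\,\alpha).
\]
Hence $\ker\omega$ is spanned by $\cosh\tau\,X+i\sinh\tau\,H$ and
$\partial_\tau-iV$.

On the collar $r_2\leq|\mu|\leq r_3$ the form $\omega_1$ is decomposable and
close to $\omega$. Its kernel has a section $L=L_1+iL_2$ with $L\delta=0$,
where the real fields $L_1,L_2$ are close to $\cosh\tau\,X$ and
$\sinh\tau\,H$. There is a unique real field $R$ such that
$L'=R-i[L_1,L_2]$ lies in $\ker\omega_1$. When $a_1=0$, it is
$R=K\sinh\tau\cosh\tau\,\partial_\tau$. Because $K>0$, it follows that
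$R\delta\geq c>0$ for all small $a_1$.

Suppose that $v$ is supported in the interior of the collar, and let $u=\mu v$.
Then $|Lu|+|L'u|\leq C|Av|$. Let $(\,,)$ and $\|\cdot\|$ be the $L^2$ product and
norm with weight $\delta^{40}$. Since $L_1\delta=L_2\delta=0$, integration by
parts gives
\begin{align*}
\|Lu\|^2&=\|L_1u\|^2+\|L_2u\|^2+\Re(-i[L_1,L_2]u,u)\\
&\qquad+O\bigl(\|u\|(\|L_1u\|+\|L_2u\|)\bigr),\\
-\Re(Ru,u)&=20\int\delta^{39}(R\delta)|u|^2+O(\|u\|^2).
\end{align*}
As $-i[L_1,L_2]=L'-R$, we obtain
\begin{equation}\label{eq:basic}
\int_Y\delta^{39}|v|^2\leq C\int_Y\delta^{40}\bigl(|Av|^2+|v|^2\bigr).
\end{equation}
A partition of unity extends (\ref{eq:basic}) to all
$v\in C_c^\infty(Y;T^{-1})$.

If the lemma is false, there is a sequence of forms $a_1\to0$, with operators
$A_j$, and there are sections $v_j$ with $\int\delta^{40}|v_j|^2=1$ and
$\int\delta^{40}|A_jv_j|^2\to0$. By ellipticity the $v_j$ are bounded in
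$H^1_{\rm loc}(Y)$, so a subsequence converges in $L^2_{\rm loc}$ to some $v$.
By (\ref{eq:basic}) no mass escapes to $\partial Y$, so $v\neq0$. The limit is
annihilated by the unperturbed operator. It is therefore smooth, and $\mu v$
is a non-zero holomorphic function on $Y$ that vanishes on $D$. Its leading
term along $D$ is a non-zero holomorphic section of a positive power of the
conormal bundle. This is impossible, as that bundle has negative degree.
\end{proof}

\begin{lem}\label{lem:ext}
If $a_1$ is small enough, there is a symmetric $1$-form $a$ on
$Z\cap\{|\mu|\leq r_4\}$ with $(\omega+da)^2=0$ and with $a=a_1$ for
$|\mu|\geq r_3$. The form $a/\mu$ is of class $C^{10}$, and it tends to $0$ in
$C^{10}$ as $a_1\to0$.
\end{lem}

\begin{proof}
We look for $a=\chi a_1+\mu b$, with $b=0$ outside $Y$. The equation is
\begin{equation}\label{eq:nonlin}
2Bb=-\mu\,\omega_1^2-Q(b),\qquad Q(b)=\mu\,d(\mu b)\wedge d(\mu b).
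\end{equation}
Fix a small $c>0$. For $x\in Y$, let $|e|_{k,x}$ be the $C^{k,1/2}$ norm of the
coefficients of $e$ on the ball of radius $c\delta(x)$ about $x$, after this
ball is rescaled to unit size. Put
$\|e\|_{k,s}=\sup_x\delta(x)^{-s}|e|_{k,x}$.

Let $e$ be a $T$-valued $4$-form with $\|e\|_{10,20}\leq1$, so that
$\int\delta^{-40}|e|^2\leq C$. Complete $C_c^\infty(Y;T^{-1})$ in the norm
$(\int\delta^{40}|Av|^2)^{1/2}$. By Lemma~\ref{lem:est} and the Riesz
representation theorem, the completion contains a unique $v$ such that
\[
\int_Y\delta^{40}A\phi\wedge{*}\overline{Av}=-\int_Y\phi\,e
\quad\text{for all }\phi\in C_c^\infty(Y;T^{-1}),
\]
and $\int\delta^{40}|v|^2\leq C$. By (\ref{eq:transp}), the form
$\mathcal Re=\delta^{40}{*}\overline{Av}$ satisfies $B\mathcal Re=e$.

Divided by $\delta^{40}$, the last identity is a scalar second-order equation
for $\bar v$, with principal symbol $\pm|\mu^2\omega_1\wedge\xi|^2$. On the
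rescaled balls it is uniformly elliptic, with uniformly smooth coefficients.
There the right-hand side is $O(\delta^{-18})$ in $C^{10,1/2}$ and, since
$\dim Y=4$, $v$ is $O(\delta^{-22})$ in $L^2$. The interior Schauder estimates
give $|v|_{12,x}\leq C\delta(x)^{-22}$. Thus $\mathcal R$ is a linear right
inverse of $B$ with
\[
\|\mathcal Re\|_{11,17}\leq C\|e\|_{10,20}.
\]
After averaging over the stabilizer of $Z$ in $G$, we may assume that
$\mathcal R$ is equivariant.

The quadratic term recovers the weight lost by $\mathcal R$. Indeed,
$\|d(\mu b)\|_{10,16}\leq C\|b\|_{11,17}$ and $16+16\geq20$, so
\[
\|Q(b)-Q(b')\|_{10,20}\leq
C\bigl(\|b\|_{11,17}+\|b'\|_{11,17}\bigr)\|b-b'\|_{11,17}.
\]
Hence $b\mapsto-\frac12\mathcal R(\mu\,\omega_1^2+Q(b))$ is a contraction of a
small ball, and it preserves the symmetry of $\mu b$. Its fixed point solves
(\ref{eq:nonlin}) and tends to $0$ with $a_1$. The derivatives of $b$ of order
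at most $11$ are $O(\delta^6)$, so the extension of $b$ by zero has the
required regularity.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:real}}

{\em Step 1: extension of $\beta$.} For $\zeta\in Z$ near the shell and small
$t\in\C$, let $\Phi_\beta(\zeta,t)$ be the image of $\zeta$ under the time-$t$
map of the $J_\beta$-holomorphic Reeb field of $\beta$. Then
$\Phi_\beta^*\beta=\beta|_Z+dt$, and likewise for $\alpha$. On a fixed
neighbourhood of the shell, therefore,
\[
(\Phi_\beta\circ\Phi_\alpha^{-1})^*\beta=\alpha+\pi^*a_1,\qquad
a_1=(\beta-\alpha)|_Z.
\]
The map $\Phi_\beta\circ\Phi_\alpha^{-1}$ is equivariant and close to the
identity. Cut it off along the geodesics of a $G$-invariant metric, and do the
same near the conjugate shell. This gives an equivariant diffeomorphism of
$\mathcal N$ that is the identity near $S$. After pulling $\beta$ back by it, we
may assume that $\beta=\alpha+\pi^*a_1$ on a fixed neighbourhood of the shell.

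Take $a$ from Lemma~\ref{lem:ext}. Use $\alpha+\pi^*a$ near
$Z\cap\{|\mu|<r_4\}$, its conjugate under $\sigma$ near the conjugate set, and
$\beta$ near $\{w=\bar z,\ r_3<|\mu|<1/r_3\}$. If $W$ is thin enough,
independently of $\beta$, these patch to an admissible form on
$P\setminus D_\pm$. We call it $\beta$ again; near $S$ it is unchanged.

Near $D_+$ we have $\beta=\alpha+\mu b$, where $b$ is small in $C^{10}$. So
$\mu\,\beta\wedge d\beta$ extends across $D_+$ and is $C^9$-close to
$\mu\,\alpha\wedge d\alpha$. At points of $D_+$ it equals
\[
dz\wedge d\mu\wedge(\tfrac12e^{2\lambda}dw+e^\lambda b).
\]
Hence $J_\beta$ extends across $D_+$. The extension is $C^9$-close to $J$ and is
integrable by continuity; this regularity suffices for the
Newlander--Nirenberg theorem. Along $D_+$ the forms $d\mu$ and $dz$ have type
$(1,0)$. It follows that $D_+$ is a complex hypersurface, that $z|_{D_+}$ is
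holomorphic, and that $\beta$ has a simple pole on $D_+$ with polar part a
non-zero multiple of $dz$. By symmetry the same is true of $D_-$, with $w$ in
place of $z$.

\smallskip
{\em Step 2: rational curves.} In a local trivialization of $P$, the graph of
$y:\PP^1\to\C^2$ is a $J_\beta$-complex curve when $y$ solves a first-order
equation, which for $J_\beta=J$ is $\bar\partial y=0$. The map
\[
y\mapsto(\bar\partial y,y(0)),\qquad
C^{2,1/2}(\PP^1;\C^2)\to C^{1,1/2}(\Lambda^{0,1}\otimes\C^2)\oplus\C^2,
\]
is an isomorphism. Shrink $W$ slightly. By the implicit function theorem, each
$x\in D_+$ lies on a unique $J_\beta$-complex sphere $C_x$ close to the fibre
through $x$. The map $(x,\mu)\mapsto(y_x(\mu),\mu)$ is $C^1$-close to the
identity, so the $C_x$ foliate an open set $P'$ that contains a fixed
neighbourhood of $P|_M$. Each $C_x$ meets each of $D_\pm$ once, transversely.

The linearized problem at $C_x$ is also uniquely solvable. So the normal bundle
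of $C_x$ has $H^1=0$, and evaluation at $x$ is an isomorphism on $H^0$; hence
the bundle is trivial. By Kodaira's theorem~\cite{Kod}, a compact complex
submanifold whose normal bundle has $H^1=0$ moves in a holomorphic family with
tangent space $H^0$. By uniqueness, the members of this family are among our
spheres. Therefore $P'$ is a holomorphic $\PP^1$-bundle with fibres $C_x$ and
with holomorphic sections $D_\pm$. Uniqueness also shows that $G$ permutes the
fibres near $P|_M$, and that $\iota$, which fixes $D_+$ pointwise, preserves
each fibre.

The map
\[
C_x\mapsto\bigl(z(C_x\cap D_+),\,w(C_x\cap D_-)\bigr)\in M\times\overline M
\]
is holomorphic, equivariant and $C^1$-close to the inclusion of $W$. After
another slight shrinking, we use it to identify the base of $P'$ with an open
set that contains a fixed neighbourhood of the diagonal.

\smallskip
{\em Step 3: the metric.} Let $\nu$ be a local holomorphic fibre coordinate on
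$P'$ that is $0$ on $D_+$ and $\infty$ on $D_-$. Then $\iota$ acts by
$\nu\mapsto-\nu$. The restriction of $\beta$ to $C_x$ has at most simple poles
at $0$ and $\infty$, so it is a constant multiple of $d\nu/\nu$. It is odd
under $\iota$, so it vanishes. Thus at each point $\beta$ is the pull-back of a
covector on the base. This covector is odd in $\nu$ and has the simple poles
described in Step 1. In the new base coordinates, therefore,
\[
\beta=\nu^{-1}c_+(z,w)\,dz+\nu\,c_-(z,w)\,dw,
\]
where $c_\pm$ are holomorphic and nowhere zero.

The holomorphic metric $\g=4c_+c_-\,dz\,dw$ does not depend on the choice of
$\nu$. The map $\Psi$ that sends a point to its covector is an equivariant
biholomorphism of $P'\setminus D_\pm$ onto the complex unit covectors of $\g$,
and $\Psi^*\alpha_\g=\beta$. Near $|\mu|=1$, the form $\beta$ is close to
$\alpha$ and the new projection is $C^1$-close to the old one. Hence
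$\g=e^{2f}\g_0$ with $f$ uniformly small. By equivariance, $f$ is real on $M$
and descends to $\Sigma$, and $\Psi(S)=S_\g M$. Finally, $\Psi$ is $C^\infty$
near $S$ because $J_\beta$ is. \qed

\section{The metrics}

Assume now the hypotheses of Theorem~\ref{thm:a}. We construct an admissible
form $\beta$ that equals $\alpha$ at all real points. From here on
$S=S_{\g_0}\Sigma$. If $\Sigma=\R\PP^2$, we lift $\beta$ to the double cover in
order to apply Proposition~\ref{prop:real}; the resulting $\Psi$ descends.

\subsection{An elliptic orbit}

\begin{lem}\label{lem:orbit}
Near some closed orbit $\gamma\subset S$ there are analytic coordinates
$(t,x,y)\in\R/2\pi\Z\times\R^2$ in which $\gamma=\{x=y=0\}$ and
\[
\alpha=h(I)\,dt+\tfrac12(x\,dy-y\,dx),\qquad I=\tfrac12(x^2+y^2),
\]
where $h$ is analytic, $h(0)>0$ and $h'$ is not constant.
\end{lem}

\begin{proof}
Let $\gamma$ be a circle on which $F_0$ takes its minimum $s_0$. The Birkhoff
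normalization of an analytic function with a non-degenerate minimum in the
plane converges (see~\cite{Vey}). So a disc transverse to $\gamma$ has analytic
coordinates in which $d\alpha=dx\wedge dy$ and $F_0$ is a function of $I$. By
sliding the disc along the flow, we arrange that $\alpha$ restricts to
$\frac12(x\,dy-y\,dx)=I\,d\theta$. The return map preserves $I$ and area, so it
is the rotation by an analytic angle $\Omega(I)$, and the return time $T$
satisfies $dT=I\,d\Omega$. Put $2\pi h=T-I\Omega$. The model form
$h\,dt+I\,d\theta$ has Reeb field $(\partial_t-h'\partial_\theta)/(h-Ih')$. On
the disc $t=0$ it has the same restriction, return map and return time as
$\alpha$. The two flows therefore extend the identification of the discs to an
isomorphism of contact forms.

Suppose that $h=h_0+cI$. If $c$ is rational, then some time-$T$ map is the
identity near $\gamma$, hence everywhere, contrary to hypothesis. So $c$ is
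irrational.

Continue the tori around $\gamma$ to a maximal family of regular components
$T_s\subset F_0^{-1}(s)$, $s_0<s<s_1$. The form $\alpha$ is closed on $T_s$. Let
$A_1(s),A_2(s)$ be its periods over the $t$- and $\theta$-cycles, and let
$\mathcal V(s)$ be the contact volume swept out between $\gamma$ and $T_s$.
These functions are analytic, so the identities
\[
A_1=2\pi h_0+cA_2,\qquad\mathcal V=2\pi h_0A_2,
\]
which hold near $s_0$, hold on $(s_0,s_1)$. As $c$ is irrational, the period of
$\alpha$ over any non-zero class in $H_1(T_s;\Z)$ is a non-constant affine
function of $\mathcal V$. Moreover $\mathcal V'>0$. A closed orbit has positive
action and is a critical point of the action, so no $T_s$ contains one.

As $s\to s_1$, the tori accumulate on a critical circle $\gamma'$, which is a
local maximum or a saddle. In the first case $\gamma$, $\gamma'$ and the $T_s$
fill $S$, so the flow has only two closed orbits. This contradicts the
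Lyusternik--Schnirelmann theorem on three closed geodesics, applied to $M$.

In the second case, a double cover of a neighbourhood of $\gamma'$ has smooth
transverse coordinates in which $F_0=s_1-xy$ and, for $s$ near $s_1$, the sheet
$\{xy=s_1-s,\ x,y>0\}$ lies over $T_s$. Since $\gamma'$ is a closed orbit, the
loop $x=y=\sqrt{s_1-s}$ has action $2\,{\rm length}(\gamma')+O(s_1-s)$. Its
class in $T_s$ is thus non-zero, and so
$\mathcal V(s_1)-\mathcal V(s)=O(s_1-s)$. But the region
$\{0<xy<s_1-s,\ x,y>0\}$ alone has volume of order
$(s_1-s)\,|\log(s_1-s)|$. This contradiction completes the proof.
\end{proof}

\subsection{A potential whose moments vanish}

We shall break each resonance by a potential all of whose powers have mean
zero, because such a potential does not alter the normal form away from the
resonance. No non-zero real-valued function has this property. On a torus of
negative action, however, complex conjugation has no fixed points, and the
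reality condition takes the weaker form below.

\begin{lem}\label{lem:U}
For every $\ell>0$ there is a bounded, non-constant, $2\pi$-periodic
holomorphic function $U$ on $|\Im\psi|<\ell$ such that
\[
U(\bar\psi+\pi)=\overline{U(\psi)},\qquad
\int_0^{2\pi}U(\psi)^m\,d\psi=0\quad(m\geq1).
\]
\end{lem}

\begin{proof}
In the variable $\zeta=e^{i\psi}$, the map $\psi\mapsto\bar\psi+\pi$ is the
antipodal map $j(\zeta)=-1/\bar\zeta$. Let $r=e^{-\ell-1}/8$. The circle
$\Gamma$ with diameter $[-r,1/r]$ surrounds $0$ and is $j$-invariant. The disc
$\Delta=\{|\zeta+3r|\leq r\}$ lies outside $\Gamma$ but inside the unit circle.
The complement of $\Gamma\cup\Delta\cup j\Delta$ has two components, one
containing $0$ and the other $\infty$.

Let $\varepsilon>0$ be small. Consider the function that is $0$ near $\Gamma$,
$u=2(\zeta+3r)/r$ near $\Delta$, and $\overline{u\circ j}$ near $j\Delta$. By
Runge's theorem, a Laurent polynomial $E$ approximates it within $\varepsilon$
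on $\Gamma\cup\Delta\cup j\Delta$. By averaging, we may assume that
$E\circ j=\overline E$. Then $|E|\leq\varepsilon$ on $\Gamma$ and, by
Rouch\'e's theorem, $E(\Delta)$ contains the closed unit disc.

Let $p$ be a polynomial with $p(0)=0$, and let $\|p\|$ be its maximum modulus
on the unit disc. Split $\phi=p\circ E$ as $\phi_++\phi_-$, where $\phi_-$
collects the negative powers of $\zeta$. By Schwarz's lemma,
$|\phi|\leq\varepsilon\|p\|$ on $\Gamma$. Since $\Delta$ is outside $\Gamma$,
Cauchy's formula on $\Gamma$ gives
\[
|\phi_+(0)|+\max_\Delta|\phi_-|\leq C\varepsilon\|p\|,
\]
where $C$ depends only on $r$. On the other hand,
$\|p\|\leq\max_\Delta|\phi|$. If $C\varepsilon\leq\frac12$, we conclude that
$|\phi_+(0)|\leq2C\varepsilon\max_\Delta|\phi_+|$. By the Hahn--Banach theorem,
there is a complex measure $\nu$ on $\Delta$, of mass at most $2C\varepsilon$,
such that $\phi_+(0)=\int\phi_+\,d\nu$ for all such $p$. Since $\Delta$ is
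inside the unit circle, Cauchy's formula on that circle turns this identity
into
\begin{equation}\label{eq:moments}
\int_0^{2\pi}E^m\,v\,d\psi=0\quad(m\geq1),\qquad
v=1-\int_\Delta\frac{\zeta\,d\nu(a)}{\zeta-a}.
\end{equation}

On $|\Im\psi|<\ell+1$ the function $v$ is holomorphic and equals
$1+O(\varepsilon)$. Because $E\circ j=\overline E$, the integrals in
(\ref{eq:moments}) also vanish with $\overline{v\circ j}$ in place of $v$.
Replace $v$ by $v+\overline{v\circ j}$ divided by its mean, which is real. Let
$\tilde\psi$ be $\psi$ plus the primitive of $v-1$ with mean zero. The map
$\tilde\psi$ is $O(\varepsilon)$-close to the identity and commutes with
$\psi\mapsto\bar\psi+\pi$. For small $\varepsilon$ its inverse is defined on
$|\Im\psi|<\ell$. As $d\tilde\psi=v\,d\psi$, the function
$U=E\circ\tilde\psi^{-1}$ has the stated properties.
\end{proof}

\subsection{The form $\beta$ and the metric $\g$}\label{ssec:beta}

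Complexify the coordinates of Lemma~\ref{lem:orbit}, and put
$\xi=(x+iy)/\sqrt2$, $\eta=(x-iy)/\sqrt2$. Then
\[
I=\xi\eta,\qquad\alpha=h(I)\,dt+\tfrac i2(\xi\,d\eta-\eta\,d\xi),\qquad
\sigma(t,\xi,\eta)=(\bar t,\bar\eta,\bar\xi).
\]
Let $\mathcal U_\rho=\{|\Im t|,|\xi|,|\eta|<\rho\}$. Fix $\rho$ so small that
the coordinates are valid near $\overline{\mathcal U}_\rho$, that this set is
disjoint from its image under $\iota$, and that $h-Ih'\neq0$ for
$|I|\leq\rho^2$.

Since $h'$ is not constant, there are distinct negative numbers $I_n\to0$ such
that $h'(I_n)=p_n/q_n$, with $p_n,q_n$ integers and $q_n$ {\em odd}. Choose
disjoint closed discs $\Delta_n\subset\{\Re I<0,\ |I|<\rho^2\}$, centred at
$I_n$, in which $h'$ takes the value $p_n/q_n$ only at $I_n$. Write $c\Delta_n$
for the concentric disc with $c$ times the radius. The $n$-th {\em hole} is the
compact set
\[
\mathcal H_n=\overline{\mathcal U}_\rho\cap\{I\in\Delta_n\}.
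\]
It is disjoint from $S$, because $I\geq0$ on $S$.

Fix $n$, and write $p,q$ for $p_n,q_n$. Near $\mathcal H_n$, define
$\theta\in\C/2\pi\Z$ by $\xi=\sqrt{-I}\,e^{i\theta}$ and
$\eta=-\sqrt{-I}\,e^{-i\theta}$. Put
\[
\psi=q\theta+pt,\qquad k(I)=h(I)-pI/q.
\]
Then $k'(I_n)=0$ and
\[
\alpha=h(I)\,dt+I\,d\theta=k(I)\,dt+q^{-1}I\,d\psi.
\]
The conjugation is $\sigma(t,\theta,I)=(\bar t,\bar\theta+\pi,\bar I)$. As $q$
is odd, it sends $\psi$ to $\bar\psi+\pi$ modulo $2\pi$. Take $U$ from
Lemma~\ref{lem:U}, with $\ell>\max_{\mathcal H_n}|\Im\psi|$. For
$\epsilon>0$, put
\[
\beta_n=\alpha+\epsilon U(\psi)\,dt=E_n\,dt+q^{-1}I\,d\psi,\qquad
E_n=k(I)+\epsilon U(\psi).
\]
This form is holomorphic, $\sigma^*\beta_n=\bar\beta_n$, and
$dE_n\wedge d\beta_n=0$.

\begin{lem}\label{lem:collar}
For small $\epsilon$ there is a holomorphic $\sigma$-equivariant map $\Phi$,
defined near $\mathcal H_n\cap\{I\notin\frac12\Delta_n\}$, such that
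$\Phi^*\alpha=\beta_n$ and $\Phi^*k(I)=E_n$. As $\epsilon\to0$, it tends to the
identity on a fixed neighbourhood of the closure of this set.
\end{lem}

\begin{proof}
Since $k'\neq0$ on the set in question, the equation
$k(I')=k(I)+\epsilon U(\psi)$ has a unique solution $I'$ near $I$. Solving for
$I$ instead gives a convergent series
\[
I-I'=\sum_{m\geq1}c_m(I')\,\epsilon^mU(\psi)^m.
\]
By Lemma~\ref{lem:U}, this has mean zero in $\psi$ for each fixed $I'$. So
there is a unique periodic function $\mathcal G(I',\psi)$ of mean zero with
$\mathcal G_\psi=(I-I')/q$. Then
\[
\beta_n=k(I')\,dt+q^{-1}I'd\psi+\mathcal G_\psi\,d\psi
=h(I')\,dt+I'd\theta+d\mathcal G-\mathcal G_{I'}\,dI'.
\]
As $h-Ih'\neq0$, there are unique functions $u_1,u_2$ with
\[
h(I')u_1+I'u_2=\mathcal G,\qquad h'(I')u_1+u_2=\mathcal G_{I'}.
\]
They satisfy $h(I')\,du_1+I'du_2=d\mathcal G-\mathcal G_{I'}\,dI'$. Hence
$\Phi(t,\theta,I)=(t+u_1,\theta+u_2,I')$ pulls $\alpha$ back to $\beta_n$.
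Equivariance follows from the uniqueness of each choice.
\end{proof}

Let $\chi(|I-I_n|)$ be a cut-off function that is $1$ near $\frac12\Delta_n$
and $0$ outside $\frac34\Delta_n$. In the coordinates $(t,\theta,I)$, put
$\Phi_\chi={\rm id}+\chi\cdot(\Phi-{\rm id})$. Define a smooth form $\alpha_n$
on $\overline{\mathcal U}_\rho$, supported in $\mathcal H_n$, by
\[
\alpha+\alpha_n=
\begin{cases}
\beta_n&\text{if }I\in\frac12\Delta_n,\\
\Phi_\chi^*\alpha&\text{if }I\in\Delta_n\setminus\frac12\Delta_n.
\end{cases}
\]
A holomorphic $4$-form on a threefold vanishes, so
$(d\alpha+d\alpha_n)^2=0$. Extend $E_n$ from $\frac12\Delta_n$ to the rest of
$\mathcal H_n$ as $\Phi_\chi^*k(I)$. Then
\begin{equation}\label{eq:En}
dE_n\wedge d(\alpha+\alpha_n)=0\ \text{ on }\mathcal H_n,\qquad
E_n=k(I)\ \text{ if }I\notin\tfrac34\Delta_n.
\end{equation}

As $\epsilon\to0$, $\alpha_n$ tends to $0$ in $C^\infty$. Choose
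$\epsilon=\epsilon_n>0$ so small that $\sum\alpha_n$ converges in $C^\infty$,
with a sum as small as we wish. Put $\beta=\alpha+\sum\alpha_n$ on
$\mathcal U_\rho$. Extend $\beta$ to $\iota\,\mathcal U_\rho$ by the rule
$\iota^*\beta=-\beta$, and by $\alpha$ elsewhere.

The compact set $\partial\mathcal U_\rho\cap\{\Re I\leq0\}$ is disjoint from
$S$. Let $\mathcal N$ be an invariant neighbourhood of $S$ that avoids it; this
choice does not depend on the $\epsilon_n$. On $\mathcal N$ the form $\beta$ is
smooth, and it is admissible because the holes are disjoint. Each $\alpha_n$
vanishes near $S$, so $\beta-\alpha$ vanishes to infinite order along $S$.

Let $\g$ and $\Psi$ be given by Proposition~\ref{prop:real}. On $S$ we have
$\Psi^*\alpha_\g=\beta=\alpha_{\g_0}$, which is part 1 of
Theorem~\ref{thm:a}. Part 3 follows from Paternain's theorem~\cite{Pat}: a
hamiltonian flow on a compact regular $3$-dimensional energy level has zero
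topological entropy if it has a smooth integral whose critical set is a finite
disjoint union of submanifolds of positive codimension.

\subsection{Real-analytic non-integrability}

It remains to prove part 2. Suppose that $S_\g\Sigma$ carries a non-constant
analytic first integral. Extend it holomorphically and pull it back by $\Psi$.
This gives a smooth $J_\beta$-holomorphic function $F$ on $\mathcal U_r$, for
some $r<\rho$, whose restriction to $S$ is a first integral of the flow of
$\g_0$.

The flow is minimal on a dense set of the real tori $I={\rm const}$. So, near
$\gamma$, $F|_S$ is a function of $I$, and its Taylor series along $\gamma$ has
the form $\sum c_mI^m$. This series is not constant, since a non-constant
analytic function on $S_\g\Sigma$ is nowhere flat. Let $m\geq1$ be least with
$c_m\neq0$. Because $J_\beta-J$ is flat along $S$, the Taylor series of $F$ at a
point of $\gamma$ is holomorphic in $(t,\xi,\eta)$. It is therefore equal to
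$\sum c_j(\xi\eta)^j$. If $t,\theta$ are real and $I<0$, then
$|\xi|=|\eta|=|I|^{1/2}$, and hence
\begin{equation}\label{eq:nonzero}
I\,\partial_IF=\tfrac12(\xi\partial_\xi+\eta\partial_\eta)F
=mc_mI^m+O(|I|^{m+1/2})\neq0
\end{equation}
once $|I|$ is small.

Let $\mathcal O\subset\mathcal U_r$ be the open set where $I\neq0$ and
$I\notin\bigcup\frac34\Delta_n$. The map $I$ is a submersion of
$\mathcal U_r\cap\{I\neq0\}$ onto $\{0<|I|<r^2\}$ with connected fibres. So
$\mathcal O$ is connected, and so is
$\mathcal O_n=\mathcal U_r\cap\{I\in{\rm int}\,\Delta_n\}$ for large $n$. On
$\mathcal O$ we have $\beta=\alpha$, so $F$ is holomorphic in the usual sense.
The functions $\partial_tF$ and $(\xi\partial_\xi-\eta\partial_\eta)F$ vanish
on $\mathcal O\cap S$, hence on $\mathcal O$. That is, $dF\wedge dI=0$ on
$\mathcal O$.

By (\ref{eq:En}), $E_n$ is $J_\beta$-holomorphic on $\mathcal O_n$, and the
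$J_\beta$-holomorphic form $dF\wedge dE_n$ vanishes on
$\mathcal O\cap\mathcal O_n$. It therefore vanishes on all of $\mathcal O_n$.
Choose a point with $I=I_n$, with $t,\theta$ real, and with $U'(\psi)\neq0$.
Since $k'(I_n)=0$, at this point
\[
dE_n=\epsilon_nU'(\psi)\,d\psi\neq0.
\]
So $dF$ is a multiple of $d\psi$ there, and $\partial_IF=0$. For large $n$ this
contradicts (\ref{eq:nonzero}). The proof of Theorem~\ref{thm:a} is
complete. \qed

\section{Regularity}

We prove Theorem~\ref{thm:b}. Near each point of
$S\setminus(\gamma\cup\iota\gamma)$ we have $\beta=\alpha$, so $\Psi$ is
analytic there.

Let $d_n\in(0,1]$ be a lower bound for the distance from
$\mathcal H_n\cup\iota\mathcal H_n$ to $S$. Since $\Lambda_m\to\infty$, the
number $\inf_m(d_n\Lambda_m)^m$ is positive. In section~\ref{ssec:beta} we may
therefore also require that
\[
e_n:=\|\alpha_n\|_{C^1}\leq2^{-n}d_n^{\,5}\inf_m\,(d_n\Lambda_m)^m.
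\]
The tensor $J_\beta-J$ is $O(e_n)$ on $\mathcal H_n\cup\iota\mathcal H_n$, and
it vanishes outside the union of these sets.

Let $u$ be analytic on $S_\g\Sigma$. Then $v=u\circ\Psi$ extends to a smooth
$J_\beta$-holomorphic function near $S$. So $\bar\partial_Jv$ is $O(e_n)$ on
$\mathcal H_n\cup\iota\mathcal H_n$ and is zero elsewhere. Take a
$J$-holomorphic coordinate ball $\mathcal B\subset\C^3$, centred on $S$, in
which $S$ is $\R^3$. The Bochner--Martinelli formula reads
\[
v(x)=\int_{\partial\mathcal B}v\,\mathcal K(\cdot,x)
-\sum_n\int_{\mathcal B\cap(\mathcal H_n\cup\iota\mathcal H_n)}
\bar\partial_Jv\wedge\mathcal K(\cdot,x).
\]
The coefficients of $\mathcal K(\zeta,x)$ are analytic functions of
$\zeta-x\neq0$, homogeneous of degree $-5$. Their derivatives of order $m$ are
thus at most $C^{m+1}m!\,|\zeta-x|^{-5-m}$. On $S\cap\frac12\mathcal B$ the
series may be differentiated term by term along $S$, and the derivatives of
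$v|_S$ of order $m$ are at most
\[
C^{m+1}m!\Bigl(1+\sum_ne_nd_n^{-5-m}\Bigr)\leq2C^{m+1}m!\,\Lambda_m^m.
\]
We may assume from the start that $\Lambda_m$ is non-decreasing, by replacing
it with $\inf_{j\geq m}\Lambda_j$; then the same bound covers the lower-order
derivatives. Finitely many balls cover $S$, which proves the estimate for
$\Psi$.

For $\Psi^{-1}$, exchange the roles of $J$ and $J_\beta$. A $J$-holomorphic
function $v$ has $\bar\partial_{J_\beta}v=O(e_n)$ on the same sets and
$\bar\partial_{J_\beta}v=0$ elsewhere. The $J_\beta$-holomorphic charts induced
by analytic charts of $S_\g\Sigma$ distort distances by bounded factors, so the
same calculation applies. \qed

\section{Products}

We prove Theorem~\ref{thm:c}. Let $H$ be the hamiltonian of $\g$, and extend
$F_0\circ\Psi^{-1}$ to a function $F_1$ on $T^*\Sigma\setminus0$ that is
homogeneous of degree zero. Then $H$ and $e^{-1/H}F_1$ are smooth on
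$T^*\Sigma$. Together with the integrals of $(N,{\bf k})$, they make the product
completely integrable.

Let $F$ be a real analytic first integral on the unit sphere bundle of the
product; other energy levels reduce to this one by scaling. For $0<s<\pi/2$,
define
\[
F_s(p_1,p_2)=F(\cos s\cdot p_1,\ \sin s\cdot p_2),\qquad
(p_1,p_2)\in S_\g\Sigma\times S_{\bf k}N.
\]
If $X_1,X_2$ are the geodesic fields of the two factors, then
$X_1F_s=-\tan s\,X_2F_s$. These fields commute and preserve the product of the
Liouville measures. In $L^2$, therefore,
\begin{align*}
(X_1F_s,X_1F_{s'})&=-\tan s\,(X_2F_s,X_1F_{s'})\\
&=-\tan s\,(X_1F_s,X_2F_{s'})
=\frac{\tan s}{\tan s'}\,(X_1F_s,X_1F_{s'}).
\end{align*}
So this product vanishes for $s'\neq s$. Letting $s'\to s$ gives $X_1F_s=0$. By
part 2 of Theorem~\ref{thm:a}, $F_s$ does not depend on $p_1$.

Consequently, if a common level set of analytic integrals contains a point
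$(p_1,p_2)$ with $p_1,p_2\neq0$, then it contains
$\{H=H(p_1)\}\times\{p_2\}$. This submanifold is not isotropic. The regular
level sets of an integrable system, commutative or not, are isotropic. Hence
the product is not integrable with analytic integrals. \qed

\end{document}
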